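# Cubulated hyperbolic groups have cubulated hyperbolic extensions by free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every cubulated hyperbolic group $Q$ embeds into the automorphism group of a free group $F_k$ of finite rank in such a way that $F_k\rtimes Q$ is again hyperbolic and cubulated. In particular $F_k\rtimes Q$ is linear over $\mathbf Z$, and the construction may be iterated. Every finite index subgroup of $Q$ is a congruence subgroup for this embedding.

## Introduction and statement of results

The dynamics of a single automorphism of $F_k$ is always tame. Levitt and Lustig [LL] proved that, after passing to a power, all orbits in $F_k\cup\partial F_k$ converge. They compare this with the convergence property, and ask what global information can be obtained for groups of automorphisms.

The most complete information is available for a *hyperbolic* subgroup $\Gamma\subset\mathrm{Aut}(F_k)$ containing the inner automorphisms. Its action on $\partial F_k$ is then semi-conjugate to the convergence action on $\partial\Gamma$ [Mi]. Which groups occur as $Q=\Gamma/F_k$, and what can be said about $\Gamma$?

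The group $Q$ must be hyperbolic [Mo]. It may be cyclic [BF, Br], free [BFH, Uy], or virtually free with torsion [DT]. To our knowledge, $Q$ is virtually free in all examples in the literature. The analogous problem for surface groups is also well known; the closest result is the construction of purely pseudo-Anosov surface subgroups by Kent and Leininger [KL].

A hyperbolic group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Cubulating a hyperbolic extension is a separate problem, because the kernel is exponentially distorted and the splittings of $Q$ do not give quasiconvex splittings of $\Gamma$. Hagen and Wise [HaW] solved it for $Q=\mathbf Z$. Manning, Mj and Sageev [MMS] cubulated certain surface-by-free groups.

**Theorem I.** *Let $Q$ be a cubulated hyperbolic group. There exist $k\ge2$ and a homomorphism $Q\to \mathrm{Aut}(F_k)$, injective into $\mathrm{Out}(F_k)$, such that $F_k\rtimes Q$ is hyperbolic and cubulated.*

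The hypothesis is necessary: $Q$ is a retract of $F_k\rtimes Q$, hence quasiconvex. It holds for closed hyperbolic surfaces and 3-manifolds, and for closed hyperbolic manifolds of simplest arithmetic type in every dimension (see §10).

The cubulation of the extension has consequences which do not follow from hyperbolicity.

**Theorem II.** *The action in Theorem I may be chosen so that the following hold.*

1. *The subgroup $F_k\rtimes Q$ of $\mathrm{Aut}(F_k)$ is linear over $\mathbf Z$, and its quasiconvex subgroups are separable.*
2. *Every finite index subgroup of $Q$ contains the kernel of the action of $Q$ on some finite characteristic quotient of $F_k$.*
3. *The sequence $\Gamma_0=Q$, $\Gamma_1=F_k\rtimes Q$ continues to an infinite sequence of cubulated hyperbolic groups $\Gamma_{i+1}=F_{k_i}\rtimes\Gamma_i$, with $k_i\ge2$.*

The usual method, ping-pong with high powers, cannot respect the relations of $Q$. We instead place a finite graph $G_x$ over each vertex $x$ of a cube complex $X$ on which $Q$ acts. When $x$ crosses a hyperplane, some ends of edges of $G_x$ slide along paths. Slides belonging to intersecting hyperplanes commute, so a finite index subgroup of $Q$ acts on $\pi_1G_x$ (§4).

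There are two kinds of slides. Those of the first kind prevent cancellation, and make a small cancellation argument possible (§5). Those of the second kind are chosen at random, and ensure that no loop remains undisturbed along a long geodesic (§6). The difficulty is that a geodesic may follow a hyperplane, along which many edges are not allowed to move. This is dealt with in §§2 and 3.

We prove hyperbolicity in §7. In §8 we cubulate the extension, by making it act on a CAT(0) square complex whose hyperplanes cut the fibers. The proofs are completed in §9.

## 1. Preliminaries

### 1.a. Cubulated hyperbolic groups

A hyperbolic group is cubulated if and only if it is virtually compact special [Ag, Wi]. This property passes to quasiconvex subgroups. We use the following facts.

**(C1)** If a hyperbolic group $G$ acts properly and cocompactly on a CAT(0) cube complex, some finite index subgroup acts freely with special quotient [Ag]. The group $G$ is linear over $\mathbf Z$, and its quasiconvex subgroups are separable [HW].

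**(C2)** If a hyperbolic group $G$ splits over a quasiconvex subgroup, the vertex groups are quasiconvex [Bo]. If they are cubulated, so is $G$ [Wi, Theorem 13.3].

**(C3)** Let a hyperbolic group $G$ act cocompactly on a CAT(0) cube complex, with quasiconvex hyperplane stabilizers. Then cell stabilizers are quasiconvex. If they are cubulated, so is $G$ [GM, Theorems A and D].

### 1.b. Lifting solutions from finite quotients

Let $G$ be hyperbolic and cubulated, and let $\mathcal H$ be a finite family of quasiconvex subgroups, not all finite. It induces a finite almost malnormal family $\mathcal P$ of quasiconvex subgroups, relative to which the members of $\mathcal H$ are full and quasiconvex [GM, §6].

Choose normal subgroups $N_P$ of finite index in the groups $P\in\mathcal P$, and let $K$ be their normal closure in $G$. Each of the following statements holds once the $N_P$ are contained in suitable finite index subgroups. (This requirement makes the filling a sufficiently long $\mathcal H$-filling in the sense of [GM].)

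**(D1)** $G/K$ is hyperbolic and cubulated. This is the malnormal special quotient theorem [Wi, AGM].

**(D2)** The image of $\mathcal H$ is a family of quasiconvex subgroups of strictly smaller height ([Ag, Appendix]; for families, see [GM, §6]). Height zero means that all members are finite.

**(D3)** Fix $p_i\in G$, $H_i\in\mathcal H$, and subsets $S_i\subset H_i$, with $1\notin p_1(H_1\setminus S_1)\cdots p_n(H_n\setminus S_n)$. Then $K$ contains no product $p_1t_1\cdots p_nt_n$ with $t_i\in H_i\setminus (K\cap H_i)S_i$ [GM, §6].

**Proposition 1.1.** *Let $G$ be hyperbolic and cubulated. Consider finitely many equations $p_1t_1\cdots p_nt_n=1$, where each unknown $t_i$ ranges over a quasiconvex subgroup. Every finite index subgroup $G_1$ contains a finite index subgroup $N\lhd G$ with the following property: if $(t_i)$ solves one of the equations modulo $N$, this equation has a solution $(t_i')$ in $G$ with $t_1'\equiv t_1$ modulo $N$.*

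*Proof.* We may assume that $G_1$ is normal. We argue by induction on the height of the family of subgroups involved. If they are all finite, the result follows from residual finiteness.

Otherwise choose $K\subset G_1$ as above. For each equation apply (D3), with $S_1$ the set of first coordinates of solutions in $G$, and $S_i=\emptyset$ for $i>1$. Every solution modulo $K$ then has $t_1\in KS_1$. By (D1) and (D2), the induction hypothesis applies to $G_1/K\subset G/K$. Let $N$ be the preimage of the subgroup it provides. ∎

### 1.c. Flaring

Let $X$ be a hyperbolic graph. Suppose that we are given, for each vertex $x$, a tree $T_x$ on a fixed vertex set $\widetilde V$, with metric $d_x$. Assume that these trees are universal covers of finitely many finite graphs with nonabelian fundamental group. Assume also that $d_x$ and $d_{x'}$ are uniformly bi-Lipschitz for $x,x'$ adjacent. Let $\mathcal Y$ be the union of $X\times\widetilde V$ and the trees $\{x\}\times T_x$.

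**Lemma 1.2** (Mj–Sardar [MS]). *Suppose that there is $n$ such that, for every geodesic $x_{-n},\dots,x_n$,*
$$d_{x_{-n}}(y,z)+d_{x_n}(y,z)\ge 4\,d_{x_0}(y,z)$$
*whenever $d_{x_0}(y,z)$ exceeds a fixed constant. Then $\mathcal Y$ is hyperbolic.*

The flaring condition of [MS] concerns quasi-isometric lifts of geodesics. Over a segment of fixed length these stay boundedly close to constant lifts, so it follows from the one above.

## 2. Regions and types

Let $Q$ be an infinite hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. Distances and geodesics refer to the 1-skeleton, which is $\delta$-hyperbolic for some integer $\delta\geq1$. When measuring distances we identify a hyperplane with its carrier. Put $\rho=10\delta$. Two sets are *near* if their distance is at most $\rho$, and *far* otherwise.

By (C1) there is a finite index subgroup $Q_0$, acting freely with special quotient, such that distinct hyperplanes in a $Q_0$-orbit are far.

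Cutting $X$ along one $Q_0$-orbit of hyperplanes leaves convex subcomplexes, which we call *regions*. Each hyperplane of the orbit *bounds* two of them, one containing each side of its carrier. A geodesic *crosses* a region if it crosses a hyperplane bounding it.

An *object* is a hyperplane or a region. There are finitely many $Q_0$-orbits of objects. The stabilizer of an object acts cocompactly on it, hence is quasiconvex. Let $\kappa$ bound the number of objects meeting a ball of radius $\rho$.

Given $D\ge\rho$, a finite index subgroup $N\lhd Q_0$ is *$D$-exact* if:

- distinct objects in an $N$-orbit are at distance $>D$;
- whenever two regions $U^-,U^+$ are at distance $\le D$, an $N$-orbit of objects which has a member near $U^-$ and a member near $U^+$ has a member near both.

**Lemma 2.1.** *For every $D\ge\rho$, each finite index subgroup of $Q_0$ contains a $D$-exact subgroup.*

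*Proof.* The first condition is obtained from separability, and it passes to subgroups.

For the second, it suffices to consider finitely many pairs $U^\pm$ and one object $O$ in each $Q_0$-orbit. Let $H^\pm,H$ be their stabilizers. The set of $g$ such that $gO$ is near $U^\pm$ is a finite union of double cosets $H^\pm a^\pm H$. Apply Proposition 1.1 to the equations
$$t_1a^-t_2(a^+)^{-1}t_3=1,\qquad t_1\in H^-,\ t_2\in H,\ t_3\in H^+.$$
If the $N$-orbit of $t_1a^-O$ has a member near $U^+$, then $t_1$ is part of a solution modulo $N$. The corresponding solution in $Q_0$ gives an object $t_1'a^-O$ in the same $N$-orbit, which is near both regions. ∎

An *$N$-type* is an $N$-orbit of objects. We regard it as the union of its members when we use the words near and far. An $N$-type is *blind* for a geodesic $J$ if it is near every region crossed by $J$. We denote the set of blind types by $\mathcal B_N(J)$.

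Let $L$ be six times the number of $Q_0$-orbits of hyperplanes. A *block* is a geodesic of length $L$.

**Lemma 2.2.** *Let $N$ be $D$-exact, with $D\ge2L+2\rho$.*

1. *A geodesic $J$ of length $\ge L$ has a vertex $z$ such that every type in $\mathcal B_N(J)$ comes within $\rho/2$ of $z$. In particular, there are at most $\kappa$ blind types, and they are pairwise near.*
2. *A geodesic joining two distinct hyperplanes of type $\sigma$ crosses a region far from $\sigma$.*

*Proof.* (1) The first block of $J$ crosses six hyperplanes $W_1,\dots,W_6$ of one $Q_0$-orbit, in this order. Let $U^-$ be the region just before $W_1$, let $U^+$ be the region just after $W_6$, and choose $z\in J$ between $W_3$ and $W_4$. Then $d(z,U^\pm)>2\rho$.

A blind type has a member $O$ near both $U^\pm$. Form a geodesic hexagon with one side in $J$ containing $z$, one side in each of $U^-,O,U^+$, and two sides of length $\le\rho$. The point $z$ is within $4\delta$ of another side, which can only be the one in $O$.

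(2) Consider the block starting at the first vertex at distance $L+\rho$ from the initial hyperplane. It stays at distance at least $\rho$ from all hyperplanes of type $\sigma$. By (1), $\sigma$ is not blind for it. ∎

From now on we fix a $(2L+2\rho)$-exact subgroup $N$, and *type* means $N$-type. Two distinct types of hyperplanes bounding regions of a given type are far, since they lie in one $Q_0$-orbit.

## 3. Random families of regions

We need periodic families of regions which avoid each other, and yet are very likely to be crossed by any given long geodesic.

**Proposition 3.1.** *Given $\Delta$ and $\eta>0$, there exist $R\ge L$ and a finite index subgroup $N_1\subset N$ with the following property. For any finite graph $\mathcal C$ of valence $\le\Delta$, there are random $N_1$-invariant sets of regions $\mathcal Z_e$, indexed by the vertices of $\mathcal C$, such that:*

1. *Distinct regions of $\mathcal Z_e$ are far. If $e,e'$ are adjacent, every region of $\mathcal Z_e$ is far from every region of $\mathcal Z_{e'}$.*
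2. *There are independent random variables $\omega_e$ such that $\mathcal Z_e$ depends only on the $\omega_{e'}$ with $d(e,e')\le2$.*
3. *For every geodesic $\gamma$ of length $R$, there is a set $\mathcal E(\gamma)$ of pairwise near types with the following property. For every $e$ and every type $\sigma\notin\mathcal E(\gamma)$, with probability at least $1-\eta$, the geodesic $\gamma$ crosses a region of $\mathcal Z_e$ far from $\sigma$. The same bound holds with the condition involving $\sigma$ omitted.*

As in Agol's coloring argument [Ag], we pass to quotients in which regions are small. The quotients used here come from the canonical completion of Haglund and Wise [HW].

Let $N'\subset N$ be $D'$-exact, with $D'\geq 2L+2\rho$. We call $N'$-types *fine types*. Given a set $P$ of fine types of regions, a geodesic $J$ is *$(P,\ell)$-clean* if $\mathcal B_{N'}(J')\cap P=\emptyset$ for every geodesic $J'$ of length $\ell$ in the convex hull of $J$.

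**Lemma 3.2.** *Given $\ell$, there is $\nu=\nu(\ell)$ with the following property. For all $P$ and $\ell'$, there is a finite index subgroup $\Lambda\lhd N'$ such that:*

1. *the vertices of any region with fine type in $P$ lie in at most $\nu$ orbits of $\Lambda$;*
2. *the vertices of any $(P,\ell)$-clean geodesic of length $\ell'$ lie in distinct orbits of $\Lambda$.*

The point is that $\nu$ does not depend on $\ell'$.

*Proof.* Let $J$ be clean of length $\ell'$, and let $C$ be its convex hull, a finite complex. For each fine type $s$ of hyperplanes, let $\iota_s$ be the permutation of the vertices of $C$ which exchanges the endpoints of every edge of $C$ dual to $s$. It is well defined because these edges are disjoint.

Suppose that $s$ and $s'$ have members which cross. Since $X/N'$ is special, adjacent edges dual to $s$ and $s'$ span a square. The edges of $C$ dual to $s$ or $s'$ therefore form disjoint edges and squares, and $\iota_s$ commutes with $\iota_{s'}$.

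Thus the product of the $\iota_s$ along a path in $X$ depends only on its endpoints. Using paths from $x$ to $gx$, we get an action of $N'$ on the vertices of $C$, whose kernel does not depend on $x$. Let $\Lambda$ be the intersection of these kernels, over the finitely many $N'$-orbits of geodesics $J$.

The permutation associated to a subpath of $J$ sends its first vertex to its last vertex. This proves (2).

Let $U$ have fine type in $P$, and take $x\in U$. If two vertices of $C$ are in the same orbit of $\mathrm{Stab}_{N'}(U)$, every hyperplane separating them crosses an $N'$-translate of $U$. The fine type of $U$ is then blind for a geodesic between them, so their distance is less than $\ell$. Hence the orbits of $\mathrm{Stab}_{N'}(U)$ have cardinality bounded in terms of $\ell$. A finitely generated group has finitely many subgroups of a given index, so the index of $\Lambda\cap\mathrm{Stab}_{N'}(U)$ in $\mathrm{Stab}_{N'}(U)$ is bounded in terms of $\ell$. This proves (1). ∎

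*Proof of Proposition 3.1.* Choose $\varepsilon$ and $n$ with $\kappa(\Delta+1)\varepsilon<\eta/4$ and $(1-\varepsilon)^n<\eta/4$. Choose $N'$ as above, with $D'\ge16nL$ an integer. Let $t$ be the number of fine types.

Put $\ell_0=D'$. For $0\le a\le\kappa$, put $\nu_a=\nu(\ell_a)$. Choose $p_a>0$, and then a multiple $\ell_{a+1}\ge\ell_a$ of $L$, such that
$$(\Delta+1)(\kappa+1)\kappa\,\nu_ap_a<\eta/4,\qquad (1-p_a)^{\ell_{a+1}/(8Lt\nu_a)}<\eta/4 .$$
Let $\Lambda(P,a)$ be given by Lemma 3.2 for $P,\ell_a,\ell_{a+1}$. Let $N_1$ be the intersection of all these groups, and let $R=\ell_{\kappa+1}$.

*The families.* Each vertex $e$ chooses a set $P_e$ of fine types of regions, including each independently with probability $\varepsilon$. Let $P_e^+$ be the union of the sets chosen by $e$ and its neighbors. For each $a$, the vertex $e$ then *selects* each $\Lambda(P_e^+,a)$-orbit of regions with fine type in $P_e$, independently with probability $p_a$.

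We put $U$ into $\mathcal Z_e$ if $e$ selects $U$, if $e$ selects no other region near $U$, and if no neighbor of $e$ selects a region near $U$. Assertion (1) is clear. For (2), let $\omega_e$ consist of $P_e$ and of independent coins for all $P$, all $a$, and all $\Lambda(P,a)$-orbits.

*Choice of a scale.* Fix $\gamma$. Let $k_a$ be the maximum of $|\mathcal B_{N'}(J)|$ over geodesics $J$ of length $\ell_a$ in the convex hull of $\gamma$. We have $\kappa\ge k_0\ge\dots\ge k_{\kappa+1}\ge0$, so $k_a=k_{a+1}$ for some $a\le\kappa$. Fix $J$ of length $\ell_{a+1}$ realizing $k_{a+1}$.

A geodesic $J'$ in the hull of $J$ crosses only hyperplanes crossed by $J$, so $\mathcal B_{N'}(J')\supset\mathcal B_{N'}(J)$. If $J'$ has length $\ell_a$, equality holds by the choice of $a$. Therefore $J$ is $(P_e^+,\ell_a)$-clean unless $P_e^+$ meets $\mathcal B_{N'}(J)$. This has probability less than $\eta/4$.

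*Finding a region.* Divide $J$ into blocks. Let $\mathcal E(\gamma)$ consist of the types which are blind for more than half of the blocks. They are pairwise near by Lemma 2.2.

Let $\sigma\notin\mathcal E(\gamma)$. A geodesic enters and leaves a region at most once, so $J$ crosses at least $|J|/4L$ regions far from $\sigma$. Call them *candidates*. They meet $J$, and they are crossed by $\gamma$.

Each fine type contains at most $2|J|/D'$ candidates. The fine types containing fewer than $|J|/8Lt$ candidates account for at most $|J|/8L$ of them. So there are at least $D'/16L\ge n$ other fine types. Except with probability $\eta/4$, one of these belongs to $P_e$. Fix it.

If $J$ is clean, Lemma 3.2 shows that the candidates of this fine type lie in at least $|J|/(8Lt\nu_a)$ orbits of $\Lambda(P_e^+,a)$. Except with probability $\eta/4$, one of these orbits is selected. Let $U$ be the first candidate so selected.

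Finally, let $e'$ be $e$ or a neighbor of $e$. The fine type of $U$ belongs to $P_{e'}^+$, so for each $b$ the regions near $U$ lie in at most $\kappa\nu_b$ orbits of $\Lambda(P_{e'}^+,b)$. The coins which could exclude $U$ from $\mathcal Z_e$ have not been examined yet, since a region $U'\ne U$ near $U$ has a different fine type. By the choice of the $p_b$, they exclude $U$ with probability less than $\eta/4$.

The total probability of failure is less than $\eta$. The argument is the same if there is no $\sigma$. ∎

## 4. A family of graphs

### 4.a. The model

We build a finite oriented graph $M_0$. A *track* of type $\sigma$, where $\sigma$ is a type of hyperplanes, is an oriented arc
$$m_1\,\beta_1\,m_2\,\beta_2\cdots\beta_6\,m_7 .$$
The $m_i$ are edges, called *markers*. Each $\beta_i$, called a *battery*, is an arc with one edge for each type $\tau$ of regions far from $\sigma$. The terminal end of that edge is a *battery end* of type $\tau$.

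For each type $\tau$ of regions take two graphs $\Theta_\tau$ and $\Theta'_\tau$, called *thetas*. Each has two vertices, its *foot* and its *top*, and one track from the foot to the top for each type of hyperplanes bounding regions of type $\tau$.

We add the following edges to the disjoint union of the thetas.

- For each battery end of type $\tau$, a *link* from its vertex to the foot of $\Theta_\tau$.
- Two *spokes* from a new vertex, the *hub*, to each vertex of each theta.

This is $M_0$. An edge of a track has the type of the track, and a link has the type $\tau$ above. Spokes have no type.

The initial end of every edge is called its *random end*. The *stem* of a battery end is its link. For each random end $h$ and each type $\tau$ of regions, we choose a *stem* going from the vertex of $h$ to the foot of $\Theta'_\tau$. It consists of one spoke or two distinct spokes, and does not contain the edge of $h$.

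Let $\overline M_0$ be obtained by collapsing each theta to a point. Let $\overline M$ be a connected finite cover of $\overline M_0$ of girth at least $3$, and let $M$ be the induced cover of $M_0$. Thetas lift homeomorphically, and we lift all the terminology to $M$.

Let $\mathcal C$ be the graph whose vertices are the edges of $M$, two distinct edges being adjacent if their distance in $M$ is at most $4$. Its valence is bounded by some $\Delta$ depending only on $M_0$. Take sets $\mathcal Z_e$ as in Proposition 3.1. The number $\eta$, the cover, and the outcome of the random choice will be specified in §6.

### 4.b. Raising ends

We assign a family $\mathcal F_h$ of pairwise far regions to each end $h$ of an edge of $M$.

- For a battery end of type $\tau$, it consists of all regions of type $\tau$.
- For the random end of $e$, it consists of the regions of $\mathcal Z_e$ which are far from the type of $e$ (all of $\mathcal Z_e$ if $e$ is a spoke).
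- For all other ends it is empty.

A region $U\in\mathcal F_h$ determines a stem for $h$, and a theta at the end of this stem. We say that $h$ is *raised* at the vertices of $U$. It is *at rest* at the vertices lying in no region of $\mathcal F_h$. An edge is at rest if both its ends are.

For each vertex $x$ of $X$, let $G_x$ be obtained from $M$ by detaching every raised end and attaching it to the top of its theta. All graphs $G_x$ have the same vertex set $V$ and the same edges, and $G_{gx}=G_x$ for $g\in N_1$. The definitions and Proposition 3.1(1) give:

**Lemma 4.1.**

1. *If $U\in\mathcal F_h$, the edges of the corresponding stem are at rest within distance $1$ of $U$. Distinct ends raised at the same vertex have stems with no common edge.*
2. *The edges of a track of type $\sigma$ are at rest on the carriers of all hyperplanes of type $\sigma$.*
3. *If regions in the families of two distinct random ends determine the same theta, they are far.* ∎

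### 4.c. Transport

Let $xx'$ be an edge of $X$, dual to $W$. If an end $h$ is at rest at $x$ and raised at $x'$, then $W$ bounds a region of $\mathcal F_h$. We slide $h$ along its stem, and then along the track of its theta which has the type of $W$. If $h$ is lowered, we do the reverse.

By Lemma 4.1, the paths used are at rest on the whole carrier of $W$. So these slides commute, and define an isomorphism from the fundamental groupoid of $G_x$ to that of $G_{x'}$, equal to the identity on $V$. We call it *transport*.

If $W$ and $W'$ cross in a square, they move different ends, and neither moves an edge along which the other slides. Thus transport around the square is trivial. Since $X$ is simply connected, transport along a path depends only on its endpoints.

We have $\chi(G_x)=\chi(M)<0$, so some component of $G_x$ has a nonabelian fundamental group $F$. Transport identifies the vertex sets of the universal covers $T_x$ of the corresponding components. We get a graph $\mathcal Y$ as in §1.c. An extension of $N_1$ by $F$ acts on it freely and cocompactly. This extension splits, because of the stabilizer of $X\times\{y\}$ for $y\in\widetilde V$. We write it
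$$E=F\rtimes N_1 .$$

## 5. Counting events

Let $\lambda$ be a reduced path or a reduced loop, viewed as a word in the edges. We transport it along a geodesic of $X$, reducing at each stage.

We divide the crossing of a hyperplane into *moves*, one for each theta involved. A move uses one track $\pi$. It raises or lowers either a single random end, or all battery ends whose links lead to that theta. We describe a raising move; a lowering move is its inverse.

A slide along a subgraph never cancels letters outside that subgraph, since neither the slide nor its inverse can increase their number. First slide the moving ends to the foot. This changes only letters in stems. Then slide them along $\pi$. This changes only the *gaps*, that is, the subpaths of $\pi$ (possibly trivial) between consecutive letters outside $\pi$, or at the extremities of the word.

A gap is unchanged unless exactly one of the ends adjacent to it moves. In that case we say that an *event* occurs. A subpath of $\pi$ between the foot and some vertex is then replaced by the subpath between the top and that vertex. So in an event each of the seven markers of $\pi$ is either destroyed or created. Markers are not destroyed or created otherwise.

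**Lemma 5.1.** *Suppose that, on the carrier of a hyperplane of type $\sigma$, the word contains a subword $(m_i\beta_im_{i+1})^{\pm1}$ of a track of type $\sigma$. Suppose that these two markers survive until the geodesic reaches the carrier of another hyperplane of type $\sigma$. Then an event occurs between them in the meantime.*

*Proof.* All edges of the subword are initially at rest. By Lemma 2.2(2), some battery end of $\beta_i$ moves. Consider the first move involving an end $h$ at an inner vertex of the subword. Until then the subword is unchanged, since an event destroying part of it would destroy the markers.

The other end of the subword at that vertex does not take part in this move. After the first half of the move, $h$ is therefore adjacent in the word to an edge of its stem. This edge does not move, so there is an event. ∎

**Proposition 5.2.**

1. *If a reduced path $\lambda$ is transported to $\lambda'$ along a geodesic, the number of events is at most $|\lambda|+|\lambda'|$.*
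2. *Let $u$ be a subpath of a track of type $\sigma$ containing at least two markers. Transport between the carriers of two distinct hyperplanes of type $\sigma$ does not send $u$ to $u$.*

*Proof.* We use the Euler characteristic count of small cancellation theory. Write the successive words on horizontal lines. Draw a vertex for each event, and a strand for each occurrence of a marker throughout its life. Surviving markers keep their order, so the picture is planar. Every event has valence $7$, and there are no loops.

We claim that no two strands join the same two events. Otherwise choose such a pair bounding an innermost disc. Suppose that the disc has $r\ge1$ interior vertices. After deleting one of the two strands, it contains a simple planar graph with $r+2$ vertices and at least $7r/2$ edges. This is impossible, since such a graph has at most $3r$ edges.

So the disc has no interior vertex, and by minimality no interior strand. The two strands are then consecutive markers of one track, created together at one hyperplane and destroyed together at another hyperplane of the same type. No event occurs between them, contradicting Lemma 5.1.

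If there are $r$ events, at most $3r$ strands join two events. Hence $7r\le6r+|\lambda|+|\lambda'|$, which is (1).

For (2), take a geodesic between the two carriers which crosses neither hyperplane, and suppose that $u$ is transported to $u$. Collapse the first and last lines of the picture to two additional vertices. The proof of the claim applies to these vertices as well, so the graph is simple. If there are $r\ge1$ events, we get $7r/2\le3r$ again. If there are none, two strands join the additional vertices. Both cases are impossible. ∎

## 6. Every loop is disturbed

**Proposition 6.1.** *One may choose $\eta$, the cover $M$, and the sets $\mathcal Z_e$, so that every nontrivial reduced loop in any $G_x$ undergoes an event along every geodesic of length $R$ starting at $x$.*

### 6.a. The choices

Let $\gamma$ be a geodesic of length $R$. We choose $\mathcal E(\gamma)$ to depend only on the $N_1$-orbit of $\gamma$. An edge of $M$ is *exceptional* if its type is in $\mathcal E(\gamma)$. It is *idle* if its random end does not move along $\gamma$. It is *bad* if it is idle and not exceptional. By Proposition 3.1, an edge is bad with probability at most $\eta$. Edges at distance $>20$ from each other depend on disjoint sets of variables.

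Let $C>20$ be a constant depending only on $M_0$, to be determined in §6.c. A *chain* is a sequence of edges at pairwise distances $>20$, consecutive ones being at distance $\le C$. Let $b$ bound the number of edges within distance $C$ of an edge, in any cover of $M_0$.

Put $\eta=1/2b$. This determines $R$ and $N_1$. Let $w$ be the number of $N_1$-orbits of geodesics of length $R$. Choose $m$ such that
$$3\,(2b)^{-m}\,(wm^2b^m+1)<1 .$$
None of these numbers depends on the cover. We now choose $\overline M$ with girth large compared to $Cm$.

For each orbit of $\gamma$ and each chain of $m$ edges, the probability that all these edges are bad is at most $(2b)^{-m}$. Each such condition shares variables with at most $wm^2b^m$ others. By the Lovász local lemma [AS], we may fix an outcome such that *there is no chain of $m$ bad edges, for any $\gamma$*.

Suppose now that a loop $\lambda$ undergoes no event along $\gamma$. We shall reach a contradiction.

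### 6.b. A stationary loop

A random end moves alone, so any occurrence of its edge produces an event when it moves. Hence a move of a random end leaves $\lambda$ unchanged, and its edge is absent from $\lambda$ at that time.

In a move of battery ends without events, the occurrences of the moving edges come in pairs. A pair reads $f\bar f'$ when the ends are raised, and $f\,l\,\bar l'\bar f'$ when they are at rest, where $l,l'$ are the links. Moves of other types do not affect these subwords.

Call a battery edge *active* if its battery end moves along $\gamma$. Write all pairs of active edges in the form $f\,l\,\bar l'\bar f'$. This gives a reduced loop $\lambda^*$ which does not depend on time. It lies in the graph $M_{\mathcal R}$ obtained from $M$ by raising the set $\mathcal R$ of ends which are raised all along $\gamma$. It satisfies:

$(*)$ *every occurrence of an active edge is followed, at its terminal end, by its link.*

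All edges of $\lambda^*$ are idle. This is clear except for the links just inserted. But the random end of a link of type $\tau$ only moves outside the regions of type $\tau$, and at such a time the link is present in the loop.

### 6.c. The loop is small

The exceptional edges of $M_0$ form a forest. Indeed, each theta has at most one exceptional track, because the types of its tracks are pairwise far. An exceptional link starts on a track whose type is far from its own, so it is the only exceptional edge at its initial vertex.

Hence a subpath of $\lambda^*$ with more edges than $M_0$ contains either a non-exceptional edge, which is bad, or an edge with an end $h\in\mathcal R$. In the second case the stem of $h$ is idle, by Lemma 4.1. If $h$ is a random end, the stem consists of spokes, which are bad. If $h$ is a battery end, its edge and its link cannot both be exceptional, so one of them is bad.

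Consecutive edges of $\lambda^*$ are at bounded distance in $M$. So any subpath of $\lambda^*$ is followed at bounded distance by a sequence of bad edges with bounded steps, all bounds depending only on $M_0$.

Let $e_1$ be the first term of this sequence. Let $e_{i+1}$ be the successor of the last term within distance $20$ of $e_i$. For a suitable $C$, depending only on $M_0$, this is a chain. It has fewer than $m$ terms, so $\lambda^*$ has diameter $O(Cm)$ in $M$.

Let $\widehat M$ be the cover of $M$ induced by the universal cover $S$ of $\overline M$. By our choice of girth, $\lambda^*$ lifts to a loop in the corresponding graph $\widehat M_{\mathcal R}$.

### 6.d. Small loops do not exist

Every embedded cycle in a theta contains at least six active edges. Indeed, it consists of two tracks whose types are far, so by Lemma 2.2 one of them is not blind for $\gamma$. Each battery of this track has an active edge.

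Choose $\mathcal R'\subset\mathcal R$ minimal such that $\widehat M_{\mathcal R'}$ contains a nontrivial reduced loop $\mu$ satisfying $(*)$. The vertices of the tree $S$ are thetas and hubs; we call them *nodes*.

By Lemma 4.1(1), an edge with raised ends, together with their stems, projects to a nontrivial reduced path in $S$. So it joins distinct nodes. Moreover, the two sides of an edge $e$ of $S$ are joined only by $e$ and possibly one other edge $e^\#$, which has a raised end $h$ whose stem contains $e$. If $e^\#$ exists, then $e$ is at rest.

The loop $\mu$ is not contained in one node, since it would contain an active edge and violate $(*)$. Let $\Theta$ be a terminal node of the subtree of $S$ spanned by the vertices of $\mu$, and let $e$ be the edge of that subtree at $\Theta$. Let $u$ be a maximal subpath of $\mu$ in $\Theta$. By $(*)$, only its first and last edges may be active.

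If $\mu$ enters and leaves $u$ by the same edge, then $u$ is a nontrivial closed reduced path. It contains all edges of a cycle, which is impossible. So $u$ joins $e$ to $e^\#$. There are two cases.

- *The end of $e^\#$ in $\Theta$ is at rest.* Then $e^\#$ is an edge of $\Theta$, and the stem of its other end starts with $e$. So $u$ joins the original endpoints of $e^\#$ without using it. It contains all edges but one of a cycle, hence five active edges. This is impossible.

- *The end of $e^\#$ in $\Theta$ is raised.* Then it is $h$, and $u$ joins the foot to the top. So $u$ contains a whole track, which has no raised end and, by $(*)$, no active edge. Lower $h$ and its translates by sliding along this track and the stem. This does not affect the active edges or the links following them, so the new loop satisfies $(*)$. This contradicts the minimality of $\mathcal R'$.

Proposition 6.1 is proved. ∎

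## 7. Hyperbolicity

**Lemma 7.1.** *There are $c,c'>0$ such that any reduced path $\lambda$ undergoes at least $c|\lambda|-c'$ events along any geodesic of length $R$.*

*Proof.* There are finitely many geodesics to consider modulo $N_1$, so fix one. A move keeps the letters outside a forest, and rewrites the subword between two consecutive such letters in a way which depends only on these two letters. These subwords have bounded length.

So there is $r$ with the following property. Each event may be assigned to a letter of $\lambda$, in such a way that whether a letter receives an event depends only on the subword of radius $r$ around it.

A sufficiently long subword, away from the extremities, contains two disjoint copies of some word of length $2r+1$. If none of its letters received an event, closing it up between these copies would give a reduced loop without events. This contradicts Proposition 6.1. ∎

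**Theorem 7.2.** *The group $E$ is hyperbolic.*

*Proof.* Consider a geodesic $x_{-nR},\dots,x_{nR}$ and two vertices $y,z\in\widetilde V$. Put $d_j=d_{x_{jR}}(y,z)$ and $a_j=d_j+d_{-j}$. Proposition 5.2(1) and Lemma 7.1 give
$$a_j\ge\sum_{i=-j}^{j-1}(c\,d_i-c')\qquad(1\le j\le n).$$
In particular $a_j\ge c\,d_0-2jc'$. Substituting this into the inequality for $j=n$, we get
$$a_n\ge(n-1)c^2d_0-c'',$$
where $c''$ depends only on $n,c,c'$. Choose $n$ with $(n-1)c^2\ge5$. Then $a_n\ge4d_0$ for $d_0$ large, and Lemma 1.2 applies. ∎

## 8. Cubulating the extension

**Theorem 8.1.** *The group $E$ is cubulated.*

### 8.a. A space with fundamental group $E$

Starting with $X\times V$, we attach three kinds of pieces, $N_1$-equivariantly.

*Chords.* Consider a move, associated to a theta and to a hyperplane $W$ bounding a region $U$. Let $W^+$ be the side of the carrier of $W$ contained in $U$, and $W^-$ the other side. Let $v$ be the foot of the theta if battery ends move, and the original vertex of the moving end if a random end moves. Attach a copy of the carrier, called a *chord*, along $W^-\times\{v\}$ and $W^+\times\{\mathrm{top}\}$.

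*Cylinders.* Attach $X\times e$, first for all spokes and links $e$, then for all edges of tracks. At an end $h$, the attaching map is $x\mapsto(x,\text{position of }h)$, except on the carriers across which $h$ moves. On such a carrier it runs through the chord. For a battery end it first runs through $W^-\times l$, where $l$ is the link.

*Discs.* For each chord, attach $W\times D^2$ along the product of $W$ with the following loop. Go through the chord, return to $W^-$ in $X\times\{\mathrm{top}\}$, and go back to $v$ along the track, followed by the stem if the end is random. This makes sense by Lemma 4.1.

Call the resulting space $Y$. Pushing each chord across its disc gives the space made of the graphs $G_x$, glued by transport. So the relevant component of $Y/N_1$ has fundamental group $E$. Its universal cover $\widetilde Y$ contains $\mathcal Y$.

### 8.b. A square complex

Let $Z\subset Y$ be obtained by omitting the discs, and the cylinders of the markers $m_1,m_3,m_5,m_7$ of all tracks. We call the lifts of these cylinders to $\widetilde Y$ *sheets*.

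Collapse each component of the preimage of $Z$ to a point, each sheet to an edge, and each lifted disc $W\times D^2$ to a square. We obtain a square complex $\mathcal K$ on which $E$ acts cocompactly. It is simply connected, because the collapsed sets are connected.

**Lemma 8.2.** *The complex $\mathcal K$ is CAT(0).*

*Proof.* A corner of a square joins the terminal end of one sheet to the initial end of another, so links of vertices are bipartite. It remains to exclude two squares sharing two sheets.

A square is determined by one of its sheets and its hyperplane $W$. Two such squares would therefore come from one track of $M$ and two distinct hyperplanes of its type. Terminal ends of markers never move, so the two sheets end on $X\times\{y\}$ and $X\times\{z\}$ for some $y,z\in\widetilde V$. Over both hyperplanes, the path from $y$ to $z$ is the same subpath of the track, and it contains at least two markers. This contradicts Proposition 5.2(2). ∎

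**Lemma 8.3.** *Stabilizers of hyperplanes of $\mathcal K$ are quasiconvex in $E$.*

*Proof.* A hyperplane is a tree $\mathcal T$ whose vertices are sheets. To each sheet associate the *section* $X^{(1)}\times\{y\}\subset\mathcal Y$ at its terminal end. The stabilizer of $\mathcal T$ acts cocompactly on the union $\Sigma$ of these sections, so it suffices to show that $\Sigma$ is quasiconvex.

Sections are isometrically embedded, and those of adjacent sheets are at bounded distance. The map $\mathcal Y\to\mathcal K$ is Lipschitz and collapses sections, and $\mathcal T$ is convex in $\mathcal K$. Hence two points of $\Sigma$ at distance $r$ belong to sheets at distance $O(r+1)$ in $\mathcal T$. They are joined by a concatenation of $O(r+1)$ geodesics lying in a fixed neighborhood of $\Sigma$.

We conclude as in the proof of the Morse lemma [BH, III.H.1.7]. On a geodesic with endpoints in $\Sigma$, let $p$ be a point whose distance $r$ to $\Sigma$ is maximal. Move a distance $2r$ from $p$ in each direction, stopping at the endpoints if necessary. Join the two points obtained to nearest points of $\Sigma$, and join those as above.

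This gives a geodesic polygon with $O(r+1)$ sides, one containing $p$ and all others at distance at least $r-O(1)$ from $p$. Hyperbolicity of $\mathcal Y$ gives $r=O(\log(r+2))$, so $r$ is bounded. ∎

**Lemma 8.4.** *Vertex stabilizers of $\mathcal K$ are fundamental groups of components of $Z/N_1$.*

*Proof.* The hyperplanes of $\mathcal K$ dual to markers $m_1,m_5$ are disjoint trees. The preimage in $\widetilde Y$ of each of them is a tree of copies of $X$ joined along hyperplanes, so it is simply connected. By van Kampen's theorem, cutting $\widetilde Y$ along these preimages leaves simply connected pieces.

Now cut along what remains of the preimages of the other hyperplanes. Each component of this set retracts onto a copy of $X$, so the new pieces are again simply connected. They deformation retract onto the components of the preimage of $Z$. ∎

*Proof of Theorem 8.1.* By Lemmas 8.2 and 8.3, and (C3), cell stabilizers of $\mathcal K$ are quasiconvex. It suffices to show that vertex stabilizers are cubulated.

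Remove the cylinders and chords of $Z/N_1$ one at a time, in the reverse order of attachment. Each removal splits the fundamental group over a subgroup which projects isomorphically onto $N_1$, or onto the stabilizer in $N_1$ of a hyperplane of $X$. Such a subgroup is undistorted in $E$, because its projection is undistorted in $N_1$. So it is quasiconvex.

We are left with copies of $X/N_1$. By Lemma 8.4 and repeated use of (C2), vertex stabilizers are cubulated. ∎

## 9. Proofs of Theorems I and II

*Proof of Theorem I.* Passing to a finite index subgroup, we may assume that the torsion-free group $N_1$ is normal in $Q$. If $Q$ is finite, we take $N_1=1$ and $F=F_2$.

Induce the action of $N_1$ on $F$ to an action of $Q$ on a free product $F_k$ of copies of $F$ indexed by $Q/N_1$. The group $F_k\rtimes N_1$ is an amalgam of copies of $E$ along $N_1$.

In any hyperbolic group $F'\rtimes N_1$ with $F'$ free, the retract $N_1$ is quasiconvex. It is also malnormal: for $1\ne f\in F'$, the group $N_1\cap fN_1f^{-1}$ commutes with $f$, so it is trivial because there is no $\mathbf Z^2$. Adding the copies of $E$ one at a time, we see from the combination theorem [BF] and (C2) that $F_k\rtimes N_1$ is hyperbolic and cubulated. So is $F_k\rtimes Q$.

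An element outside $N_1$ permutes the free factors nontrivially, so it does not act as an inner automorphism. Neither does a nontrivial element of $N_1$, since $F_k\rtimes Q$ would then contain $F_k\times\mathbf Z$. ∎

*Proof of Theorem II.* Assertion (1) follows from (C1). For (3), apply Theorem I repeatedly.

For (2), let $Q'\subset Q$ have finite index, and let $f\neq1$ belong to one of the copies of $F$. Its stabilizer in $Q$ is trivial. So the equation $f^{-1}t_1ft_2=1$, with $t_1,t_2\in Q$, has only the trivial solution in $\Gamma=F_k\rtimes Q$.

Since $\Gamma$ is cubulated, we may apply Proposition 1.1 to this equation and to $F_k\rtimes Q'\subset\Gamma$. Let $\Gamma'$ be the normal subgroup obtained. Choose a characteristic subgroup $F'$ of finite index in $F_k$ contained in $\Gamma'$. If $q\in Q$ acts trivially on $F_k/F'$, then $(q,q^{-1})$ solves the equation modulo $\Gamma'$. Hence $q\in\Gamma'\cap Q\subset Q'$. ∎

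## 10. Examples and questions

### 10.a. Examples

Theorem I applies to fundamental groups of closed hyperbolic surfaces and 3-manifolds [BW], to cocompact arithmetic lattices of simplest type in $SO(n,1)$ [BHW], and to finitely presented $C'(1/6)$ groups [Wi2]. Each of these groups therefore embeds into some $\mathrm{Out}(F_k)$ in such a way that all its elements of infinite order are atoroidal.

The groups $\mathrm{Aut}(F_k)$ are residually finite. So the non-residually finite hyperbolic group announced in [OA] embeds in none of them.

### 10.b. Questions

Our subgroups need not be convex cocompact in the sense of [DT]. An edge which moves across a hyperplane is not slid over anywhere on that hyperplane, so the stabilizer of the hyperplane preserves the dual free splitting. Does every cubulated hyperbolic group virtually embed into some $\mathrm{Out}(F_k)$ with hyperbolic extension and with all nontrivial elements fully irreducible?

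Is there a hyperbolic extension of a nonabelian free group of finite rank whose quotient is not cubulated? In particular, can the quotient be an infinite group with property (T)?
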